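# Random Cones and the Self-Dual Simplex Method: No Starting Point Is Linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a linear program have $m$ constraints, $n$ variables and independent standard Gaussian data, and put $d=\min(m,n)$. Dantzig's self-dual simplex method solves it by following a path from a positive vector, the starting point. We study the expected number of pivots for an arbitrary starting point. We prove that it is always at least of order $d^{3/2}$, so that no starting point gives linear growth, and at most $d^2$ up to logarithmic factors. Both exponents are sharp. In particular, the all-ones vector analysed by Smale is optimal up to an absolute constant, for all $m$ and $n$. The proofs rest on an exact formula for the expected angles of the random cones met by the path, in which every row and every column carries its own parameter.

## 1. Introduction

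### 1.1. Summary of main results

Let $A\in\mathbb R^{m\times n}$, $b\in\mathbb R^m$ and $c\in\mathbb R^n$ have independent standard Gaussian entries. Fix vectors $u\in(0,\infty)^m$ and $v\in(0,\infty)^n$, together called the *starting point*, and consider the programs

$$\text{maximize }\langle c-tv,x\rangle\quad\text{subject to}\quad Ax\le b+tu,\quad x\ge0.\tag{1.1}$$

For large $t$ the origin is optimal. The *self-dual simplex method* [7] decreases $t$ and pivots whenever the current basis ceases to be optimal. It stops at $t=0$, or earlier with a certificate of primal or dual infeasibility. Let $N_{u,v}$ be the number of pivots.

Scaling $A$ or $(b,c)$ does not change $N_{u,v}$, so this is Smale's spherically symmetric model [15]. Smale counts the steps of Lemke's algorithm, which follows the same path with two steps per pivot [11]. We determine the smallest and the largest rate of growth of $\mathbb EN_{u,v}$ over all starting points.

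### 1.2. A collection of results

Throughout, $d=\min(m,n)$, and $C$ denotes an absolute constant.

**Theorem 1.1 (Arbitrary starting points).** *For all $m,n\ge1$ and every starting point,*

$$C^{-1}d^{3/2}\le \mathbb EN_{u,v}\le C\,d^2\log^C(m+n+1).$$

**Theorem 1.2 (Extremal starting points).**

(a) *For all $m,n\geq 1$ we have $\mathbb EN_{\mathbf 1,\mathbf 1}\le Cd^{3/2}$. Hence $\inf_{u,v}\mathbb EN_{u,v}$ is of exact order $d^{3/2}$.*

(b) *Let $m=n$. Suppose that every interval $(a,2a]$ contains at most $\mathfrak w$ coordinates of $u$ and at most $\mathfrak w$ coordinates of $v$. Then $\mathbb EN_{u,v}\ge C^{-1}n^2/\sqrt{\mathfrak w}$.*

Both theorems follow from the exact formula in Theorem 3.2. The lower bounds are proved in Section 4 and the upper bounds in Section 5.

**Remark 1.3 (On the scope).** By conditioning, the starting point may be random, provided it is independent of $(A,b,c)$. We prove nothing about starting points computed from the data. The power of the logarithm has not been optimized.

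### 1.3. Motivation to allow arbitrary starting points

A number of pivots roughly linear in the dimension has been observed in practice since Dantzig [7]. For the start $\mathbf 1$, Smale [15] wrote the expected number of steps as a sum of solid angles of random cones and bounded it by $C_m(\log n)^{m(m+1)}$. Megiddo [14] obtained a bound depending only on $d$. It is exponentially large, and [6] lists it as the best known for this start.

Adler and Megiddo [2], Todd [17], and Adler, Karp and Shamir [1] obtained $O(d^2)$ by changing the starting point. Their algorithms correspond to $(\varepsilon,\varepsilon^2,\dots)$ with $\varepsilon\downarrow0$; see [13]. A quadratic lower bound for this start is also proved in [2]. The polynomial bounds of Borgwardt [5] and of smoothed analysis [16, 6, 3] concern other algorithms and models.

To our knowledge, the order of growth was thus known only for this limiting start, and it was open whether a better choice gives linear growth. Theorem 1.1 shows that none does. The case $\mathfrak w=1$ of Theorem 1.2(b) gives the quadratic lower bound for every $\varepsilon\le1/2$.

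The method is modelled on the analysis of beta cones by Kabluchko and Steigenberger [10]. They give each generator its own parameter and factor the contribution of each index set into an internal and an external angle. The difficult internal angles are then controlled through the fact that these products sum to one. Here the parameters are the coordinates of $u$ and $v$. The external factors are products of normal distribution functions, and the internal factors are integrals over orthants. We never evaluate the latter. A product formula separates rows from columns, after which the products become probabilities; see (2.3).

Counting solutions by a Gaussian change of variables is the Kac–Rice method, used for random games in [12]. The two auxiliary Gaussian vectors below are those of Gordon's comparison theorem [9], although they enter here through an identity.

## 2. Notation and facts from linear programming and probability

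### 2.1. General notation

We write $|x|$ for the Euclidean norm and $\hat x=x/|x|$. The standard normal density and distribution function are $\varphi$ and $\Phi$. Put $\bar\Phi=1-\Phi$ and $\lambda=\varphi/\bar\Phi$, so that $\lambda(a)\asymp1+a$ for $a\ge0$. The symbols $\lesssim,\gtrsim,\asymp$ hide absolute constants. In moment bounds they may depend on the order of the moment.

### 2.2. Bases and breakpoints

A *basis of size $k$* is a pair $I\subseteq[m]$, $J\subseteq[n]$ with $\#I=\#J=k$. With $B=A_{IJ}$, define $x\in\mathbb R^J$, $y\in\mathbb R^I$ and, for $i\notin I$ and $j\notin J$, the slacks $w_i,z_j$ by

$$Bx=b_I+tu_I,\quad B^\top y=c_J-tv_J,\quad w_i=b_i+tu_i-A_{iJ}x,\quad z_j=tv_j-c_j+A_{Ij}^\top y.\tag{2.1}$$

The basis is *optimal* at $t$ if these $m+n$ affine functions of $t$ are nonnegative. Given $A$, their slopes are fixed and their values at $0$ have a joint density. Almost surely, therefore, no two vanish together. Each basis is then optimal on an interval, possibly empty, in whose interior it is the only optimal basis. These intervals tile the half-line on which (1.1) is solvable, and the method traverses them from right to left. Thus $N_{u,v}$ is the number of nonempty bases that are optimal for some $t>0$.

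A *breakpoint* of a basis is a positive endpoint of its interval. Let $\mathcal W_k,\mathcal X_k,\mathcal W_k',\mathcal X_k'$ be the expected numbers of breakpoints of bases of size $k$ at which some $w_i$, $x_j$, $z_j$, $y_i$, respectively, vanishes. The substitution $(A,b,c,u,v)\mapsto(-A^\top,-c,-b,v,u)$ exchanges primed and unprimed quantities.

Let $N_1$ count the visited bases of size one. Every visited nonempty basis has one or two breakpoints, so

$$\tfrac12\Sigma\le\mathbb EN_{u,v}\le\mathbb EN_1+\Sigma,\qquad \Sigma=\sum_{k=2}^d(\mathcal W_k+\mathcal X_k+\mathcal W'_k+\mathcal X'_k).\tag{2.2}$$

### 2.3. Thresholds and overshoots

Let $h\in\mathbb R^m$ and $g\in\mathbb R^n$ be independent standard Gaussian vectors. For $\tau>0$ put $p=\tau u$ and $I(\tau)=\{i:h_i>p_i\}$. On pairs $(\tau,I)$ with $\#I=k$ define the measure

$$\nu_k(d\tau,I)=\mathbb P[I(\tau)=I]\,\frac{d\tau}{\tau}=\prod_{i\in I}\bar\Phi(p_i)\prod_{i\notin I}\Phi(p_i)\,\frac{d\tau}\tau .$$

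Let $\tau_k$ be the $k$-th largest ratio $h_i/u_i$, let $i_k$ be its index, and put $I_k=\{i_1,\dots,i_k\}$. For $\tau>0$ and $i\in I$,

$$\mathbb P[\tau_k\in d\tau,\ I_k=I,\ i_k=i]=p_i\lambda(p_i)\,\nu_k(d\tau,I).\tag{2.3}$$

Define $q=\sigma v$, $J(\sigma)$, $\nu'_k$, $\sigma_k$ and $j_k$ in the same way from $g$ and $v$.

A sum of independent Bernoulli variables with variance $V$ has no atom larger than $V^{-1/2}$; see [4]. The variance of $\#I(\tau)$ lies between half its mean and its mean. Using Chebyshev's inequality when the mean is below $k/2$, we obtain

$$\mathbb P[\#I(\tau)=k]\lesssim k^{-1/2}\qquad(\tau>0).\tag{2.4}$$

An *overshoot at level $a\ge0$* is a positive variable $\eta$ with density $\varphi(a+\cdot)/\bar\Phi(a)$. Uniformly in $a$, the variable $(1+a)\eta$ has a bounded density and exponential tails, and hence variance $\asymp1$.

For a vector $\tilde\eta$ of $k$ independent variables normalized in this way, $\mathbb P[\|\tilde\eta\|_1\le\varepsilon k]\le(C\varepsilon)^k$. Consequently $\|\tilde\eta\|_1/k$ and $|\tilde\eta|/\sqrt k$ have bounded moments of every fixed real order $r$, uniformly in $k\ge \frac14-r$. We call these facts the *overshoot bounds*.

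### 2.4. A product formula

For $\alpha,\beta\ge0$, $k>0$ and $0<\rho<1$, put $\Delta=1-\rho^2$ and

$$K_\rho(\alpha,\beta)=\frac1{\sqrt\Delta}\exp\Big(-\frac{\rho^2(\alpha^2+\beta^2)+2\rho\alpha\beta}{2\Delta}\Big),\qquad G_k(\alpha)=\int_0^\infty r^{k-1}e^{-r^2/2-\alpha r}\,dr .$$

With $\theta=\rho^2/\Delta$ and $Z=\rho(\alpha+\rho\beta)(\beta+\rho\alpha)/\Delta^2$, differentiation gives

$$\rho\,\partial_\rho K_\rho=(\theta-Z)K_\rho=-(\partial_\alpha^2-\alpha\partial_\alpha)K_\rho.\tag{2.5}$$

The next identity is a known formula for products of parabolic cylinder functions [8]. We include a proof.

**Lemma 2.1 (Product formula).** $\displaystyle\Gamma(k)\int_0^1\rho^{k-1}K_\rho(\alpha,\beta)\,d\rho=G_k(\alpha)G_k(\beta).$

*Proof.* Fix $\beta>0$. By (2.5) and integration by parts, the left-hand side solves $F''-\alpha F'=kF$, and it is bounded on $[0,\infty)$. The solutions of this equation are spanned by $G_k(\alpha)$ and the unbounded function $G_k(-\alpha)$. By symmetry and continuity, the two sides agree up to a constant factor. At $\alpha=\beta=0$ both equal $2^{k-2}\Gamma(k/2)^2$, by the duplication formula. ∎

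Let $\pi^k_{\alpha,\beta}$ be the probability law on $(0,1)$ with density proportional to $\rho^{k-1}K_\rho(\alpha,\beta)$.

**Lemma 2.2 (Moments of $\Delta$).** *Let $k\ge2$, $\gamma=\alpha+\beta>0$ and $\rho\sim\pi^k_{\alpha,\beta}$. For every integer $r\ge2$,*

$$\|\Delta\|_{L^r}\lesssim\frac1k+\frac\gamma{\sqrt k},\qquad\|\Delta^{-1}\|_{L^r}\lesssim1+\frac{\sqrt k}\gamma+\frac1{\gamma^2},\qquad\mathbb E\Delta^{-1}\le1+\frac{\sqrt k}\gamma .$$

*Proof.* Integration by parts and (2.5) give $\mathbb E[\psi Z]=\mathbb E[\psi\,(k+\theta)+\rho\psi']$. Also $\gamma^2\theta^2\le Z\le\gamma^2/\Delta^2$. The choices $\psi=\Delta^r$ and $\psi=\theta^{r-2}$ yield

$$k\,\mathbb E\Delta^r\le2r\,\mathbb E\Delta^{r-1}+\gamma^2\,\mathbb E\Delta^{r-2},\qquad\gamma^2\,\mathbb E\theta^r\le(k+2r)\,\mathbb E\theta^{r-2}+2r\,\mathbb E\theta^{r-1}.$$

Since $\Delta^{-1}=1+\theta$, the first two claims follow from Hölder's inequality. Differentiating Lemma 2.1 in $\alpha$ gives

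$$\gamma\,\mathbb E\theta\le\mathbb E[\rho(\beta+\rho\alpha)/\Delta]=G_{k+1}(\alpha)/G_k(\alpha)\le\sqrt k,$$

which is the third. ∎

## 3. Explicit formula for the number of breakpoints

Fix a basis $(I,J)$ of size $k\ge2$. We treat two kinds of breakpoints together.

- *Case W:* $w_i=0$ for some $i\notin I$. Put $I^+=I\cup\{i\}$ and $J^-=J$.
- *Case X:* $x_j=0$ for some $j\in J$. Put $I^+=I$ and $J^-=J\setminus\{j\}$.

### 3.1. Coordinates

For $t>0$ and nonzero nonnegative vectors $x\in\mathbb R^J$ and $y\in\mathbb R^I$, define

$$\kappa_1=(1+|x|^2)^{-1/2},\quad s_1=\kappa_1|x|,\quad\kappa_2=(1+|y|^2)^{-1/2},\quad s_2=\kappa_2|y|,$$

$$\tau=t\kappa_1,\qquad\sigma=t\kappa_2,\qquad\rho=s_1s_2,\qquad S=s_1^2\kappa_2^2+s_2^2\kappa_1^2 .$$

We have $\rho^2=(1-\tau^2/t^2)(1-\sigma^2/t^2)$. Hence $(t,|x|,|y|)\mapsto(\tau,\sigma,\rho)$ is a bijection onto $(0,\infty)^2\times(0,1)$. A direct computation gives

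$$d\tau\,d\sigma\,d\rho=t\,S\,\kappa_1^2\kappa_2^2\;dt\,d|x|\,d|y|.\tag{3.1}$$

Writing $s_+=\max(s_1,s_2)$, we also have

$$\max(\kappa_1^2,\kappa_2^2)\le\Delta\le\kappa_1^2+\kappa_2^2,\qquad S\ge\tfrac12s_+^2\Delta,\qquad S\le2s_2^2\kappa_1^2\ \text{ if }\tau\ge\sigma.\tag{3.2}$$

With $p=\tau u$ and $q=\sigma v$ as before, decompose orthogonally

$$p_I=\alpha\hat y+e,\qquad q_J=\beta\hat x+f .$$

### 3.2. The tilted matrix

Let

$$\Psi=\prod_{l\in I^+}\varphi(A_{lJ}x-tu_l)\prod_{l\in J}\varphi(A_{Il}^\top y+tv_l),\qquad\mathbb E^*[\,\cdot\,]=\mathbb E[\Psi\,\cdot\,]/\mathbb E\Psi .$$

In orthonormal bases beginning with $\hat y$ and $\hat x$, write $B=\begin{pmatrix}\omega&Y^\top\\X&G\end{pmatrix}$.

**Lemma 3.1 (Tilted law).** *We have*

$$\mathbb E\Psi=\kappa_1^{\#I^+}\kappa_2^{k}\,K_\rho(\alpha,\beta)\prod_{l\in I^+}\varphi(p_l)\prod_{l\in J}\varphi(q_l).$$

*Under $\mathbb E^*$ the blocks are independent, $G$ is standard Gaussian, and*

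$$X\sim N(s_1e,\kappa_1^2\mathrm{Id}),\qquad Y\sim N(-s_2f,\kappa_2^2\mathrm{Id}),\qquad\omega\sim N\Big(\frac{s_1\kappa_2^2\alpha-s_2\kappa_1^2\beta}\Delta,\frac{\kappa_1^2\kappa_2^2}\Delta\Big).$$

*In Case W, the row $A_{iJ}$ is independent of $B$. Its component along $\hat x$ is $N(s_1p_i,\kappa_1^2)$, and its component in $\hat x^\perp$ is independent of this and standard Gaussian.*

*Proof.* The number $\mathbb E\Psi$ is the density of $(A_{I^+J}x-b_{I^+},\,B^\top y-c_J)$ at $(tu_{I^+},-tv_J)$. After multiplication by $\kappa_1$ and $\kappa_2$, these two vectors are standard Gaussian. Their only correlation is $\rho$, between the coordinates along $\hat y$ and $\hat x$. This gives the first claim. For the others, complete the squares, using $Bx=|x|(\omega,X)$, $B^\top y=|y|(\omega,Y)$ and $1+|x|^2+|y|^2=\Delta/(\kappa_1\kappa_2)^2$. ∎

Put $D=\det B$ and $\tilde D=\det(A_{I^+J^-},\,p_{I^+})$, and define

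$$\mathcal D=\frac{\mathbb E^*|D\tilde D|}{(k-1)!}.$$

For fixed index sets, this is a function of $(\tau,\sigma,\rho,\hat x,\hat y)$.

### 3.3. The formula

Given $(\tau,\sigma)$ and the index sets, we make $(\hat y,\hat x,\rho)$ random as follows.

1. Take independent overshoot vectors $\eta$ at the levels $p_I$ and $\zeta$ at the levels $q_{J^-}$.
2. In Case X, set $\zeta_j=0$, let $\mu_j\le\sqrt k$ be the mean of $|\zeta|$, and reweight the law of $\zeta$ by $|\zeta|/\mu_j$.
3. Put $\hat y=\hat\eta$ and $\hat x=\hat\zeta$. Given $(\eta,\zeta)$, let $\rho\sim\pi^k_{\alpha,\beta}$.

Denote the resulting expectation by $\mathsf E_i$ in Case W and by $\mathsf E_j$ in Case X, or simply by $\mathsf E$.

In both cases, given the directions, $|\eta|$ and $|\zeta|$ are independent with densities proportional to the integrands of $G_k(\alpha)$ and $G_k(\beta)$. Lemma 2.1 therefore gives, for $r>-k$,

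$$\mathsf E[\rho^r\mid\hat\eta,\hat\zeta]=\frac{\Gamma(k)}{\Gamma(k+r)}\,\mathsf E\big[|\eta|^r|\zeta|^r\,\big|\,\hat\eta,\hat\zeta\big].\tag{3.3}$$

**Theorem 3.2 (Expected numbers of breakpoints).** *For $k\ge2$ and every starting point,*

$$\mathcal W_k=\iint\sum_{i\in I^+}\lambda(p_i)\,\mathsf E_i\Big[\frac{\mathcal D}S\Big]\,\nu_{k+1}(d\tau,I^+)\,\nu'_k(d\sigma,J),$$

$$\mathcal X_k=\iint\sum_{j\in J}\lambda(q_j)\,\mu_j\,\mathsf E_j\Big[\frac{\mathcal D}{s_1S}\Big]\,\nu_k(d\tau,I)\,\nu'_k(d\sigma,J).$$

*The integrals include summation over the index sets.*

*Proof.* Fix the basis and the vanishing variable. At the breakpoint,

$$(b_{I^+},c_J)=(A_{I^+J^-}x-tu_{I^+},\ B^\top y+tv_J).$$

For fixed $A$, this is a linear change of variables from $(t,x_{J^-},y)$, with Jacobian $|D\tilde D|/\tau$. Given $A_{I^+J}$, $b_{I^+}$ and $c_J$, the remaining slacks are independent Gaussian variables. They are positive with probabilities $\Phi(p_l)$ and $\Phi(q_l)$. Hence the probability of this breakpoint is

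$$\int\frac{(k-1)!\,\mathcal D}\tau\;\mathbb E\Psi\prod_{l\notin I^+}\Phi(p_l)\prod_{l\notin J}\Phi(q_l)\;dt\,dx_{J^-}\,dy,$$

with all variables positive.

Pass to polar coordinates and apply Lemma 3.1 and (3.1). In Case W, the radial factors combine to

$$\frac1\tau\,\kappa_1^{k+1}\kappa_2^k\,(|x||y|)^{k-1}\,dt\,d|x|\,d|y|=\frac{\rho^{k-1}}S\,\frac{d\tau}\tau\,\frac{d\sigma}\sigma\,d\rho .$$

In Case X there is an extra factor $1/(\kappa_1|x|)=1/s_1$. Lemma 2.1 now replaces $(k-1)!\,\rho^{k-1}K_\rho\,d\rho$ by $G_k(\alpha)G_k(\beta)\,\pi^k_{\alpha,\beta}(d\rho)$.

Polar coordinates for the overshoot density give

$$G_k(\alpha)\prod_{l\in I}\varphi(p_l)\,d\hat y=\prod_{l\in I}\bar\Phi(p_l)\;\mathbb P[\hat\eta\in d\hat y].$$

The same holds for $\hat x$, with $J^-$ in place of $I$. In Case X the vector $\zeta$ has only $k-1$ free coordinates, so $G_k(\beta)$ contributes the additional weight $|\zeta|$. The remaining factor is $\varphi(p_i)=\lambda(p_i)\bar\Phi(p_i)$ in Case W and $\varphi(q_j)=\lambda(q_j)\bar\Phi(q_j)$ in Case X. Summing over bases and vanishing variables completes the proof. ∎

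From now on, $P=|p_{I^+}|$ and $Q=|q_J|$.

## 4. Results on lower bounds

### 4.1. The weight of a breakpoint

**Lemma 4.1 (Lower bound for the determinants).** *In Case W, if $k\ge3$ and $\tau\ge\sigma$, then*

$$\mathcal D/S\gtrsim|e|\,|f|^2\max\big(1,\ \rho|e|/\sqrt k\big).$$

*Proof.* Write $B^{-1}p_I=\xi_0\hat x+\xi$ with $\xi\perp\hat x$. Since $\tilde D=\pm D\,(p_i-A_{iJ}B^{-1}p_I)$, averaging over the extra row gives

$$\mathbb E^*|D\tilde D|\ge\sqrt{2/\pi}\;\mathbb E^*[D^2|\xi|].$$

Condition on $\omega,X,Y$, and rotate so that $X$ and $Y$ point along the first coordinate axes. Let $G_1$ be $G$ without its first row, and let $G_0$ be $G_1$ without its first column.

The equation $\xi_0X+G\xi=e$ implies $G_1\xi=e^\perp$, where $e^\perp$ is the component of $e$ orthogonal to $X$. Thus $|\xi|\ge\vartheta$, where $\vartheta$ is the least norm of a solution of this last system. The determinant $D$ is affine in the first row of $G$, with mean $\pm|X||Y|\det G_0$ over that row. By Jensen's inequality, symmetry of the columns of $G_1$ and the Cauchy–Binet formula,

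$$\mathbb E[D^2|\xi|]\ge|X|^2|Y|^2\,\mathbb E[\vartheta\,(\det G_0)^2]=\frac{|X|^2|Y|^2}{k-1}\,\mathbb E[\vartheta\det(G_1G_1^\top)].$$

Rotate $e^\perp$ to the last axis, and let $\chi$ be the distance of the last row of $G_1$ from the span of the others. Then $\vartheta=|e^\perp|/\chi$ and $\mathbb E\chi=\sqrt{\pi/2}$. The Gram determinant of the other rows is independent of $\chi$ and has mean $(k-1)!/2$. Altogether,

$$\mathbb E^*|D\tilde D|\ge\tfrac12(k-2)!\;\mathbb E^*|Y|^2\;\mathbb E^*\big[|X|\,|X\wedge e|\big].$$

The component of $X$ orthogonal to $e$ is $\kappa_1$ times a standard Gaussian vector of dimension $k-2$. The component along $e$ is independent of it and has mean $s_1|e|$. Also $\mathbb E^*|Y|^2\ge s_2^2|f|^2$. Hence

$$\mathcal D\gtrsim s_2^2|f|^2\,\kappa_1|e|\max\big(\kappa_1,\ s_1|e|/\sqrt k\big).$$

Divide by $S\le2s_2^2\kappa_1^2$ and use $s_1/\kappa_1\ge\rho$. ∎

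**Lemma 4.2 (Overshoots are not parallel to their levels).** *Let $\#I\ge2$, let $\eta$ be an overshoot vector at the levels $p_I$, and put $\mathsf y^2=\sum_{l\in I}(1+p_l)^{-2}$. With probability $\gtrsim1$, both $|e|\gtrsim|p_I|$ and $|\eta|\gtrsim\mathsf y$.*

*Proof.* We have $|\eta|^2|e|^2=\sum_{i<l}(p_i\eta_l-p_l\eta_i)^2$. Its mean is at least

$$\sum_{i\ne l}p_i^2\operatorname{Var}\eta_l\gtrsim\sum_{i\ne l}p_i^2(1+p_l)^{-2}\ge\tfrac12|p_I|^2\mathsf y^2,$$

by Chebyshev's sum inequality. Moreover $|e|\le|p_I|$ and $\mathbb E|\eta|^4\lesssim\mathsf y^4$. The Paley–Zygmund inequality gives $|\eta||e|\gtrsim|p_I|\mathsf y$ with probability $\gtrsim1$. Remove the event $|\eta|>C\mathsf y$ for a large $C$. On what remains, both claims hold. ∎

**Proposition 4.3 (Lower bound for the integrand).** *Let $F$ be the integrand of $\mathcal W_k$ in Theorem 3.2. If $k\ge3$ and $\tau\ge\sigma$, then*

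$$F\gtrsim k\,PQ^2\qquad\text{and}\qquad F\gtrsim\mathsf z\,P^2Q^2,\qquad\text{where }\ \mathsf z^2=\sum_{j\in J}(1+q_j)^{-2}.\tag{4.1}$$

*Proof.* Let $i^*$ maximize $p_i$ on $I^+$, and keep only the $k$ terms with $i\ne i^*$. For these terms, $|p_I|\ge P/\sqrt2$. Lemmas 4.1 and 4.2 give the first bound at once.

For the second, put $H_-=\sum_{i\in I^+\setminus\{i^*\}}\lambda(p_i)$. Convexity, applied to the levels in $I\setminus\{i^*\}$, gives $\mathsf y\gtrsim k^{3/2}/H_-$. By (3.3) with $r=1$ and Lemma 4.2,

$$\mathsf E_i\big[\rho|e|^2|f|^2\big]=\frac1k\,\mathsf E_i\big[|\eta||e|^2\big]\,\mathsf E_i\big[|\zeta||f|^2\big]\gtrsim\frac{\mathsf y\,\mathsf z\,P^2Q^2}k\gtrsim\frac{\sqrt k\,\mathsf z\,P^2Q^2}{H_-}.$$

Apply Lemma 4.1 and sum over $i\ne i^*$. ∎

### 4.2. Summation over the sizes

*Proof of the lower bound in Theorem 1.1.* With probability at least $3/4$, the empty basis is not optimal at $t=0$. The first ratio test then succeeds with probability at least $1/2$, since $A$ is independent of $(b,c)$. So $\mathbb EN_{u,v}\ge3/8$, and we may assume that $d$ is large. By symmetry, assume $n=d$.

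Put $k_0=\lfloor d/4\rfloor$. For $d/8\le k<k_0$, let $\mathcal G_k$ be the event that

- $\tau_{k_0+1}>0$ and $\sigma_{k_0+1}>0$;
- $h_{i_k},h_{i_{k+1}}\ge\varepsilon$ and $g_{j_k},g_{j_{k+1}}\in[\varepsilon,M]$;
- at most $d/16$ coordinates of $g$ exceed $M$.

The first condition has probability tending to one. Given $\tau_{k_0+1}>0$ and $I_{k_0}$, the $h_i$ with $i\in I_{k_0}$ are normal variables conditioned to exceed positive levels. Each is below $\varepsilon$ with probability at most $\varepsilon$, and the same holds for $g$. The expected number of coordinates of $g$ above $M$ is $d\,\bar\Phi(M)$. We can therefore fix absolute constants $\varepsilon$ and $M$ for which the average of $\mathbb P[\mathcal G_k]$ over these $k$ is at least $1/2$.

For a vector $p$ of levels, we have

$$L(p):=\sum_{p_l\ge\varepsilon}p_l\lambda(p_l)\lesssim|p|^2,\qquad L^M(p):=\sum_{\varepsilon\le p_l\le M}p_l\lambda(p_l)\lesssim\|p\|_1 .$$

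Suppose that $\tau\ge\sigma$ and that at least half of the levels $q_J$ are at most $M$. Then $\mathsf z\gtrsim\sqrt k$, and the second bound in (4.1) gives $F\gtrsim\sqrt k\,L(p_{I^+})L(q_J)$. On $\mathcal G_k$ the condition on $q_J$ holds at $\sigma=\sigma_k$, because $q_j\le g_j$ for $j\in J$. By (2.3),

$$\mathcal W_k\gtrsim\sqrt k\;\mathbb P[\mathcal G_k,\ \tau_{k+1}\ge\sigma_k].$$

Now exchange rows and columns. For $\sigma\ge\tau$, the first bound in (4.1) shows that the integrand $F'$ of $\mathcal W'_k$, indexed by sets $I$ and $J^+$ of sizes $k$ and $k+1$, satisfies

$$F'\gtrsim k\,|p_I|^2|q_{J^+}|\gtrsim k\,\frac{|q_{J^+}|}{\|q_{J^+}\|_1}\,L(p_I)\,L^M(q_{J^+}).\tag{4.2}$$

The ratio of norms is at least $(k+1)^{-1/2}$. Hence

$$\mathcal W'_k\gtrsim\sqrt k\;\mathbb P[\mathcal G_k,\ \sigma_{k+1}\ge\tau_k].$$

If $\mathcal G_k$ holds but both $\tau_{k+1}<\sigma_k$ and $\sigma_{k+1}<\tau_k$, then $\#I(\sigma_k)=k$ or $\#J(\tau_k)=k$. By independence and (2.4), this has probability $O(k^{-1/2})$. Therefore

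$$\mathcal W_k+\mathcal W'_k\gtrsim\sqrt k\,\big(\mathbb P[\mathcal G_k]-Ck^{-1/2}\big).$$

Sum over $k$ and use (2.2). ∎

*Proof of Theorem 1.2(b).* Every subvector $p$ of a multiple of $u$ or $v$ satisfies $\|p\|_1\le3\sqrt{\mathfrak w}\,|p|$. Indeed, its $\mathfrak w$ largest entries contribute at most $\sqrt{\mathfrak w}\,|p|$. Any remaining entries are at most $|p|/\sqrt{\mathfrak w}$, so by the dyadic condition they sum to at most $2\sqrt{\mathfrak w}\,|p|$.

Since $m=n$, we may add the condition $h_{i_{k+1}}\le M$ to $\mathcal G_k$. We then use (4.2) and its mirror image for $\mathcal W'_k$ and $\mathcal W_k$. The previous proof goes through with $k/\sqrt{\mathfrak w}$ in place of $\sqrt k$. ∎

## 5. Results on upper bounds

### 5.1. Two preliminary estimates

**Lemma 5.1 (Bases of size one).** *We have $\mathbb EN_1\lesssim d\log^2(m+n+1)$. For the start $\mathbf 1$ we have $\mathbb EN_1\le3d$.*

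*Proof.* Assume $m=d$. An optimal basis $(\{i\},\{j\})$ stays optimal when all other rows are deleted. So it suffices to treat $m=1$. Write $a_l=A_{1l}$. Optimality of column $j$ at $t>0$ implies $c_j-a_jy=tv_j$ and $c_l-a_ly\le tv_l$ for all $l$, with $y\ge0$.

If $a_j>0$, then $c_j/v_j\ge t\ge c_l/v_l$ whenever $a_l<0$. The signs of the $a_l$ are independent of $c$, so the expected number of such $j$ is at most $1$.

Let $a_j<0$. No $l$ with $v_l\le v_j$ has both $c_l>c_j$ and $a_l<a_j$. If $v_j$ is the $r$-th smallest coordinate of $v$, this has probability at most $(1+\log r)/r$. Summing over $r$ gives the first claim.

For the start $\mathbf 1$, primal feasibility with $a_j<0$ forces $t\le|b|$. Then $c_l\le|b|$ whenever $a_l<0$. If $r$ of the $a_l$ are negative, the expected number of such $j$ is at most $r\,\mathbb E\Phi(|b|)^r\le2$. ∎

**Lemma 5.2 (Upper bound for the determinants).** *Put*

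$$\mathsf A=\frac{\kappa_1\kappa_2+s_1\kappa_2\alpha+s_2\kappa_1\beta}{\sqrt\Delta}+\frac{(\sqrt k\kappa_1+s_1|p_I|)(\sqrt k\kappa_2+s_2Q)}{\sqrt k},$$

$$\mathsf B=P\Big(1+\sqrt k\kappa_2+s_2Q+\frac{s_2(\beta+\rho\alpha)}{\sqrt\Delta}\Big)+\sqrt k\,\alpha,\qquad T=\frac{\kappa_1\mathsf A\mathsf B}\Delta .$$

*Then $\mathcal D/S\lesssim T/s_+^2$ in Case W, and $\mu_j\mathcal D/(s_1S)\lesssim T/(s_1s_+^2)$ in Case X.*

*Proof.* For a standard Gaussian $a\times(a-r)$ matrix $G'$ and fixed vectors $X_1,\dots,X_r$,

$$\mathbb E\det(X_1,\dots,X_r,G')^2=(a-r)!\,|X_1\wedge\dots\wedge X_r|^2.$$

Expand $D$ along its first row. Changing signs of Gaussian columns shows that the terms are orthogonal. By Lemma 3.1 and (3.2),

$$\mathbb E^*D^2=(k-1)!\,\mathbb E^*\omega^2+(k-2)!\,\mathbb E^*|X|^2\,\mathbb E^*|Y|^2\lesssim(k-1)!\,\mathsf A^2 .$$

Let $l=\#I^+$. In Case W, append the coordinates $A_{iJ}\hat x$ and $p_i$ to $X$ and $e$. In Case X, delete from $Y$ its coordinate along the $j$-th axis, which is orthogonal to $\hat x$. In both cases

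$$\tilde D=\pm\det\begin{pmatrix}\omega&\alpha&Y^\top\\X&e&G'\end{pmatrix},$$

where $G'$ is standard Gaussian of size $(l-1)\times(l-2)$. The same expansion gives

$$\mathbb E^*\tilde D^2=(l-2)!\,\big(\mathbb E^*|\omega e-\alpha X|^2+\kappa_1^2|e|^2\,\mathbb E^*|Y|^2\big).$$

The vector $\omega e-\alpha X$ has mean $-\kappa_1^2s_2(\beta+\rho\alpha)\,e/\Delta$ and total variance $|e|^2\kappa_1^2\kappa_2^2/\Delta+(l-1)\alpha^2\kappa_1^2$. So $\mathbb E^*\tilde D^2\lesssim(l-2)!\,\kappa_1^2\mathsf B^2$. The Cauchy–Schwarz inequality, (3.2) and $\mu_j\le\sqrt k$ finish the proof. ∎

Below we also use

$$s_+^{-2}\le\rho^{-1},\qquad s_1^{-1}s_+^{-2}\le\rho^{-3/2}.\tag{5.1}$$

The weight $|\zeta|/\mu_j$ in Case X has bounded moments of all positive orders. By the Cauchy–Schwarz inequality, it does not affect estimates that hold for all moments.

### 5.2. The all-ones starting point

*Proof of Theorem 1.2(a).* Let $\tau_+=\max(\tau,\sigma)$ and $\tau_-=\min(\tau,\sigma)$, and put

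$$\varrho=(1+\tau)(1+\sigma)\rho,\qquad\chi=1+\tau_+^{-1/2}+(\tau_+\sqrt k)^{-1}.$$

*Step 1: moments.* By (3.3) and the overshoot bounds, $\mathsf E\varrho^r\lesssim1$ for every fixed $r\ge-7/4$. In Case X this uses the moment of order $r+1\geq-3/4$ of the unweighted $|\zeta|$.

Here $\alpha=\tau\|\eta\|_1/|\eta|$ and $\beta=\sigma\|\zeta\|_1/|\zeta|$. Thus $\gamma=\alpha+\beta\le2\tau_+\sqrt k$. All positive moments of $\tau_+\sqrt k/\gamma$ are bounded. For bounded $k$ this holds because $\gamma\ge\tau_+$, and for large $k$ it follows from the overshoot bounds. Lemma 2.2 gives, for every fixed $r$,

$$\|\Xi\|_{L^r}\lesssim\chi,\qquad\text{where }\ \Xi=\frac1{\tau_+\sqrt k}+\frac{\sqrt\Delta}{\tau_+}+\frac1{\sqrt\Delta}.$$

By (3.2), $\tau_+\le t\sqrt\Delta\le\sqrt2\,\tau_+$. Hence

$$\Lambda=1+\tau_-+\varrho+\frac t{1+\tau_+}\quad\text{satisfies}\quad\|\Lambda\|_{L^r}\lesssim1+\tau_- .$$

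In this proof, $\preceq$ means inequality up to a factor $C\Lambda^C$.

*Step 2: pointwise bounds.* With $s_-=\min(s_1,s_2)$, we claim that

$$ts_-\preceq1,\qquad s_+^{-2}\preceq1+\varrho^{-3/2},\qquad s_1^{-1}s_+^{-2}\preceq(1+\tau)(1+\varrho^{-3/2}).\tag{5.2}$$

If $\tau_+\le2\tau_-$, then $t\preceq1$ and $1/\rho\preceq1/\varrho$, and (5.1) applies. Otherwise $s_+^2=1-\tau_-^2/t^2\ge3/4$, so $ts_-\le2t\rho\preceq1$. In this case, either $s_1=s_+$, or $\sigma=\tau_-$ and $1/s_1\le1/\rho\preceq(1+\tau)/\varrho$. This proves (5.2).

We also have $\sigma s_2+\rho\tau\preceq\sqrt\Delta$. For $\tau_+\le1$, the left-hand side is at most $2t\sqrt\Delta$, and $t\preceq1$. For $\tau_+\ge1$, use $\Delta^{-1/2}\le t/\tau_+\preceq1$, $\rho\tau\le\varrho$ and $\sigma s_2\le\max(\tau_-,ts_-)$.

Insert $\alpha,P\lesssim\sqrt k\,t\kappa_1$ and $\beta,Q\le\sqrt k\,t\kappa_2$ into Lemma 5.2. This gives

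$$\mathsf B\preceq k\tau,\qquad\mathsf A\preceq\kappa_1\kappa_2\big(\Delta^{-1/2}+\sqrt k+\sqrt k\,t\,\Delta^{-1/2}\big).$$

Since $\kappa_1^2\le\Delta$ and $\kappa_2=\sigma/t$, we obtain $T\preceq k^{3/2}\tau\sigma\,\Xi$.

*Step 3: integration.* We have $\varrho^{-3/2}\in L^{7/6}$ with bounded norm. By Hölder's inequality, the integrands of both $\mathcal W_k$ and $\mathcal X_k$ are

$$\lesssim\sqrt k\,(1+\tau_-)^C\chi\cdot k\tau\lambda(\tau)\cdot k\sigma\lambda(\sigma).$$

By (2.3), each of $\mathcal W_k$ and $\mathcal X_k$ is therefore $\lesssim\sqrt k\,\mathbb E[(1+\tau_-)^C\chi;\ \tau_->0]$. Here $\tau$ and $\sigma$ are independent order statistics of $h$ and $g$, of rank $k$ or $k+1$.

Let $\xi$ be the one from the sample of size $d$, and let $\xi'$ be the other. Then

$$(1+\tau_-)^C\chi\le(1+\xi)^C\big(1+\xi^{-1/2}+\xi^{-1/2}(k\xi')^{-1/2}\big).$$

By (2.3), the density of $\xi'$ on $(0,1)$ is $\lesssim k$. So $\mathbb E[(k\xi')^{-1/2};\xi'>0]\lesssim1$. The densities of the $d$ order statistics of a sample sum to $d\varphi$. Consequently

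$$\sum_{k\ge2}(\mathcal W_k+\mathcal X_k)\lesssim d^{3/2}\int_0^\infty(1+\xi)^C(1+\xi^{-1/2})\varphi(\xi)\,d\xi\lesssim d^{3/2}.$$

The primed quantities are symmetric. Lemma 5.1 and (2.2) complete the proof. ∎

### 5.3. Arbitrary starting points

*Proof of the upper bound in Theorem 1.1.* Put

$$\ell=\|p_{I^+}\|_1,\qquad\ell'=\|q_J\|_1,\qquad V=1+\ell+\ell',\qquad\delta=\frac{\min(\tau,\sigma)}{\max(\tau,\sigma)}.$$

Let $R_1=2+\max_{I^+}p_l$ and $R_2=2+\max_Jq_l$. Now $\preceq$ means inequality up to a factor $C(R_1R_2)^C$. In particular, $P^2\preceq\ell\preceq k$ and $Q^2\preceq\ell'\preceq k$.

*Step 1: moments.* By (3.3) and the overshoot bounds, $\mathsf E\rho^{-7/4}\preceq1$. For every fixed $r$ we have $\|\alpha\|_{L^r}\preceq\ell/\sqrt k$. For bounded $k$ this follows from $\alpha\le\ell$. For large $k$, apply Hölder's inequality to $\alpha=\langle p_I,\eta\rangle/|\eta|$. Likewise $\|\beta\|_{L^r}\preceq\ell'/\sqrt k$.

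Since $\gamma\le P+Q$, Lemma 2.2 gives

$$\|\sqrt{k\Delta}\|_{L^r}+\|\gamma/\sqrt\Delta\|_{L^r}\preceq\sqrt V,\qquad\text{and hence}\qquad\|\mathsf B\|_{L^r}\preceq\sqrt{\ell V}.$$

From $\kappa_1^2,\kappa_2^2\le\Delta$ and $\kappa_1\kappa_2\le\delta\Delta$ we get $\kappa_1\mathsf A/\Delta\le\delta T_1+T_2$, where

$$T_1=1+\frac\alpha{\sqrt\Delta}+\sqrt{k\Delta}+P,\qquad T_2=Q+\frac\beta{\sqrt\Delta}+\frac{|p_I|\,Q}{\sqrt{k\Delta}}.$$

The preceding bounds show that $\|T_1\|_{L^r}\preceq\sqrt V$.

We claim that $\|T_2\|_{L^{3/2}}\preceq\sqrt{\ell'}$. The last part of Lemma 2.2 gives $\mathsf E[\beta^2/\Delta]\le\mathsf E[\beta^2+\sqrt k\beta]\preceq\ell'$ and

$$\mathsf E\Big[\frac{|p_I|^2}{k\Delta}\,\Big|\,\eta,\zeta\Big]\preceq1+\frac{|\eta|}{\sqrt k}\cdot\frac{\|p_I\|_1}{\langle p_I,\eta\rangle}.$$

The last fraction is the reciprocal of a convex combination of the $\eta_l$. By convexity, its moment of order $7/8$ is $\preceq1$. So the right-hand side has moment of order $3/4$ that is $\preceq1$, and the claim follows.

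On $\{\rho\le1/2\}$ we have the pointwise bound $T_2\preceq\sqrt{\ell'}$. On the complement, $\rho^{-3/2}\le3$. Write $\langle a\rangle=\sqrt a+a$. Hölder's inequality on each of the two events gives

$$\mathsf E[\rho^{-3/2}T]\preceq\delta\sqrt\ell\,V+\sqrt{\ell\ell'V}\preceq\delta\sqrt k\,\langle\ell\rangle+\langle\ell\rangle\langle\ell'\rangle .$$

By Lemma 5.2 and (5.1), the integrands of $\mathcal W_k$ and $\mathcal X_k$ are $\preceq k$ times the right-hand side.

*Step 2: integration.* For every fixed $a\geq0$ and every size $l$,

$$\int R_1^a\,\langle\ell\rangle\,d\nu_l\lesssim\log^a(m+2).\tag{5.3}$$

On $\{\ell\ge1\}$, use $\langle\ell\rangle\lesssim\sum_{i\in I^+} p_i\lambda(p_i)$, (2.3) and $R_1\le2+\max_ih_i$. On $\{\ell<1\}$ we have $R_1\le3$. For given $h$, the set $I(\tau)$ is constant while it has size $l$, so $\ell$ is proportional to $\tau$. This part is thus $\lesssim\int_0^1\sqrt\ell\,d\ell/\ell$. The analogue of (5.3) holds for $\nu'_k$.

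Finally, fix $\tau$. We have $\int_0^\infty\delta\,d\sigma/\sigma=2$. By (2.4) and the Gaussian tail bound for $\max_jg_j$,

$$\int\delta\,R_2^a\,d\nu'_k\lesssim k^{-1/2}\log^a(n+2).$$

These estimates give $\mathcal W_k+\mathcal X_k\lesssim k\log^C(m+n+1)$, and the same holds for the primed quantities. Sum over $k\le d$, and apply Lemma 5.1 and (2.2). ∎
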